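\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Lip}{\mathrm{Lip}^+_c}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Minimal $L^2$ integrals and volume asymptotics]
{Minimal $L^2$ integrals and volume asymptotics of sublevel sets of plurisubharmonic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


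\begin{abstract}
In this article, we prove that the volume of the sublevel sets of a plurisubharmonic function with arbitrary singularities is asymptotic to a power of the level times a monotone slowly varying function. In particular, the lower limits in the volume conjectures of Demailly-Koll\'ar and Jonsson-Musta\c{t}\u{a} are limits. As applications, we show that the Ohsawa measure exists as a limit, that its mass is the limit of the normalized minimal $L^2$ integrals, and that in the log canonical case it is given by a plurisubharmonic weight on the non-integrability locus.
\end{abstract}

\maketitle

\section{Introduction}

Let $\psi$ be a plurisubharmonic function near $o\in\C^n$, let $I=(f_1,\dots,f_m)$ be a nonzero tuple of holomorphic functions, and write $|I|^2=\sum|f_j|^2$. Assume that the jumping number
$$c=c_o^I(\psi):=\sup\{c'\ge0:|I|^2e^{-2c'\psi}\text{ is integrable near }o\}$$
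is finite. The strong openness property, conjectured by Demailly and proved by Guan-Zhou \cite{GZsoc}, says that $|I|^2e^{-2c\psi}$ is not integrable near $o$ (the case $I=1$ is due to Berndtsson \cite{B13}). Its quantitative form is
\begin{equation}\label{eq:JM}
\liminf_{r\to0}\frac{1}{r^2}\,\lambda\big(U\cap\{c\psi-\log|I|<\log r\}\big)>0,
\end{equation}
where $\lambda$ is the Lebesgue measure and $U$ is any neighborhood of $o$. Inequality \eqref{eq:JM} was conjectured by Demailly-Koll\'ar \cite{DK} for $I=1$ and by Jonsson-Musta\c{t}\u{a} \cite{JM14} in general. It was proved in dimension two in \cite{FJ,JM12,JM14}, and in all dimensions by Guan-Zhou \cite{GZeff}.

Such lower bounds are explained by the concavity of minimal $L^2$ integrals, which was found by Guan \cite{G19} and extended to boundary points of the sublevel sets by Bao-Guan-Yuan \cite{BGY} and Guan-Mi-Yuan \cite{GMY2,GMY3}. When the concave function is linear, these papers give the exact distribution of the weight with respect to the minimizing form, and \cite{GMY3} characterizes this rigid case on open Riemann surfaces.

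For analytic singularities, resolution of singularities shows that the volume in \eqref{eq:JM} has a leading term $Ar^2|\log r|^k$ (see \cite{AGV,DK}). For a general $\psi$, the results above place it only between multiples of $r^2$ and $r^{2-\epsilon}$. This leaves the following question.

\begin{Question}\label{Q}
For an arbitrary plurisubharmonic function, is the lower limit in \eqref{eq:JM} a limit? Does the volume scale asymptotically like $r^2$ when $r$ is multiplied by a constant?
\end{Question}

The same question arises in $L^2$ extension, where the norm of the data is taken with respect to the Ohsawa measure \cite{Oh}. This measure is known to exist as a limit for neat analytic singularities \cite{D15,Kim}. For general singularities, Zhou-Zhu \cite{ZZ} define it by an upper limit, and Kim-Wang \cite{KW} work with an Ohsawa norm in order to bypass its existence.

In this article, we answer Question \ref{Q} affirmatively in every dimension, and we identify the limit.

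\subsection{Main result: volume asymptotics of sublevel sets}

Let $M$ be an $n$-dimensional connected complex manifold with canonical line bundle $K_M$. For an $(n,0)$ form $f$, write $|f|^2=\sqrt{-1}^{n^2}f\wedge\bar f$. On open subsets of $\C^n$ we identify a function $g$ with the form $2^{-n/2}g\,dz_1\wedge\dots\wedge dz_n$, whose square norm is $|g|^2d\lambda$. Quasi-plurisubharmonic functions are not identically $-\infty$, the words ``increasing'' and ``decreasing'' are used in the weak sense, and $x_+=\max\{x,0\}$. Denote by $\Lip(M)$ the set of nonnegative Lipschitz functions on $M$ with compact support.

\begin{Definition}
A pair $(\varphi,\Psi)$ of functions on $M$ is \textbf{admissible} if $\varphi$ is quasi-plurisubharmonic, $\Psi\le0$, and there is $p>1$ such that $\varphi+p\Psi$ equals a quasi-plurisubharmonic function almost everywhere.
\end{Definition}

In this case $\varphi+a\Psi$ equals a quasi-plurisubharmonic function $\varphi_a$ almost everywhere for every $a\in[0,p]$. Any two plurisubharmonic functions $\varphi$ and $\Psi\le 0$ form an admissible pair. The sublevel sets of \cite{BGY,GMY2,GMY3} are covered by the pair $\varphi=2\max\{\psi,2\log|F|\}$, $\Psi=\min\{\psi-2\log|F|,0\}$, where $F$ is holomorphic.

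Let $f$ be a holomorphic $(n,0)$ form on $M$, and let $Z$ be the set of points near which $|f|^2e^{-\varphi-\Psi}$ is not integrable. For $\chi\in\Lip(M)$, denote
$$V_\chi(t):=\int_{\{\Psi<-t\}}\chi|f|^2e^{-\varphi}.$$

\begin{Theorem}\label{thm:main}
Let $(\varphi,\Psi)$ be admissible and let $\chi\in\Lip(M)$. Assume that
\begin{equation}\label{eq:hyp}
\int_{\supp\chi}|f|^2e^{-\varphi-a\Psi}<+\infty\quad\text{for every }a\in[0,1).
\end{equation}

$(1)$ If $\chi$ vanishes on $Z$, then $\lim_{t\to+\infty}e^tV_\chi(t)=0$.

$(2)$ Otherwise there is a positive increasing function $L$ such that
$$V_\chi(t)=(1+o(1))\,e^{-t}L(t)\quad\text{and}\quad\frac{L(t+1)}{L(t)}\to1\qquad(t\to+\infty).$$
In particular, $\Lambda(\chi):=\lim_{t\to+\infty}e^tV_\chi(t)$ exists in $[0,+\infty]$.
\end{Theorem}

The next corollary answers Question \ref{Q}.

\begin{Corollary}\label{cor:JM}
Let $\psi$ be quasi-plurisubharmonic on $M$, and let $I$ be a nonzero tuple of holomorphic functions on $M$.

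$(1)$ Let $dV_M$ be a smooth volume form and $\chi\in\Lip(M)$. Assume that $c=\min_{z\in\supp\chi}c_z^I(\psi)$ is finite and is attained at a point where $\chi>0$. Then
$$\int_{\{c\psi-\log|I|<\log r\}}\chi\,dV_M=(1+o(1))\,r^2L(-2\log r)\qquad(r\to0),$$
where $L$ is positive and increasing, and $L(t+1)/L(t)\to1$.

$(2)$ Let $M$ be a neighborhood of $o\in\C^n$ and let $c=c_o^I(\psi)<+\infty$. For all small $\rho>0$ outside a countable set, the limit
$$\lim_{r\to0}\frac1{r^2}\,\lambda\big(B(o,\rho)\cap\{c\psi-\log|I|<\log r\}\big)$$
exists in $(0,+\infty]$.
\end{Corollary}

When $M$ is compact, statement $(1)$ applies with $\chi=1$ and $I=1$ to every quasi-plurisubharmonic function with finite complex singularity exponent.

\subsection{Applications: the Ohsawa measure and minimal $L^2$ integrals}

In this subsection and the next, we assume that
\begin{equation}\label{eq:hyp2}
|f|^2e^{-\varphi-a\Psi}\text{ is locally integrable on }M\text{ for every }a\in[0,1).
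\end{equation}

\begin{Corollary}\label{cor:measure}
Let $(\varphi,\Psi)$ be admissible. There is a Borel measure $\mu$ on $M$, carried by $Z$ and not necessarily locally finite, such that for every $\chi\in\Lip(M)$,
$$\lim_{t\to+\infty}\int_{\{-t-1<\Psi<-t\}}\chi|f|^2e^{-\varphi-\Psi}=\Lambda(\chi)=\int_M\chi\,d\mu .$$
\end{Corollary}

This formula determines $\mu$ on open sets. We call $\mu$ the \textbf{Ohsawa measure} of $f$.

Now let $M$ be Stein, and let $\varphi$ and $\Psi=\psi<0$ be plurisubharmonic. For $t\ge0$, the \textbf{minimal $L^2$ integral} is
\begin{equation*}
\begin{split}
G(t):=\inf\bigg\{\int_{\{\psi<-t\}}&|F|^2e^{-\varphi}:F\in H^0(\{\psi<-t\},\cO(K_M)),\\
&(F-f)_z\in\cO(K_M)_z\otimes\I(\varphi+\psi)_z\text{ whenever }\psi(z)=-\infty\bigg\},
\end{split}
\end{equation*}
where $\I$ denotes the multiplier ideal sheaf. The concavity property says that $G(-\log r)$ is concave in $r$. We compute its slope at $r=0$.

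\begin{Theorem}\label{thm:G}
In this setting, for every $\chi\in\Lip(M)$ with $\chi\le1$,
\begin{equation}\label{eq:asmin}
e^tV_\chi(t)\le(1+o(1))\,e^tG(t)+o(1)\qquad(t\to+\infty).
\end{equation}
Moreover, $\lim_{t\to+\infty}e^tG(t)=\mu(M)$.
\end{Theorem}

The inequality $e^tG(t)\le\mu(M)$ is a form of the optimal $L^2$ extension theorem \cite{Bl,GZext,ZZ}. The new part is the opposite inequality in the limit: the fixed form $f$ is asymptotically a minimizer.

For an isolated singularity we can list all possible leading terms. Denote by $\cK_D$ the Bergman kernel of an open set $D$ on the diagonal.

\begin{Corollary}\label{cor:isolated}
Let $D\ni o$ be a bounded pseudoconvex domain, let $\psi<0$ be plurisubharmonic on $D$, and let $D_t=\{\psi<-t\}$. Assume that $e^{-a\psi}\in L^1(D)$ for all $a<1$, and that $e^{-\psi}$ is integrable outside every neighborhood of $o$ but not near $o$. Then
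$$\lim_{t\to+\infty}\cK_{D_t}(o)\,\lambda(D_t)=1,$$
and $\lambda(D_t)=(1+o(1))e^{-t+\ell(t)}$ for an increasing concave function $\ell$ with $\ell(t)=o(t)$. Every such $\ell$ occurs for some $(D,\psi)$.
\end{Corollary}

For pluricomplex Green functions, the limit of the normalized volume was related to the Azukawa indicatrix by B\l ocki-Zwonek \cite{BZ}.

\subsection{An application: adjunction for log canonical weights}

Let $\psi<0$ be plurisubharmonic on a domain $\Omega\subset\C^n$. Assume that $\psi$ is log canonical, i.e. $e^{-a\psi}$ is locally integrable for all $a<1$. Take $\varphi=0$ and $f=1$, so that $Z$ is the zero set of $\I(\psi)$. Kim-Koll\'ar \cite{KK} proved that $Z$ is seminormal. The following theorem describes the measure $\mu$ on it.

\begin{Theorem}\label{thm:adj}
$(1)$ If $U\subset\Omega$ is open and $S$ is a nowhere dense analytic subset of $Z\cap U$, then $\mu(U)=\mu(U\setminus S)$. In particular, $\mu$ is determined on the regular part of $Z$.

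$(2)$ Assume that $\Omega=\Delta^d\times\Delta^k$ and $Z=\{0\}\times\Delta^k$. Let $\cK_t(y)$ be the Bergman kernel at $0$ of $\{x\in\Delta^d:\psi(x,y)<-t\}$. As $t\to+\infty$, $\log\cK_t-t$ decreases to a function $\psi_Z$ which is plurisubharmonic or identically $-\infty$. For every $\chi\in\Lip(\Omega)$,
$$\lim_{t\to+\infty}e^t\int_{\{\psi<-t\}}\chi\,d\lambda=\int_{\Delta^k}\chi(0,y)\,e^{-\psi_Z(y)}\,d\lambda(y),$$
with the convention $0\cdot\infty=0$.
\end{Theorem}

This is a counterpart of Kawamata's subadjunction \cite{Ka} for arbitrary plurisubharmonic functions; see \cite{BP,Kim} for analytic treatments when the centre is defined by analytic singularities. It contains an inversion of adjunction: near a regular point of $Z$, the function $e^{-\psi}$ is in weak $L^1$ if and only if $e^{-\psi_Z}$ is integrable.

\begin{Remark}
The proof of Theorem \ref{thm:main} uses the norms with weights $\varphi+p(\Psi+t)_+$ and the log-convexity of their duals, as in Berndtsson \cite{B13} and Berndtsson-Lempert \cite{BL}. Their growth exponents were studied by Berndtsson \cite{B17} in finite rank, and by Nguyen-Wang \cite{NW} on Bergman spaces. Two further steps lead from exponents to asymptotic equivalence. The first is a decay estimate which is uniform in the level $t$ (Proposition \ref{p:decay}). The second is that every limit of these norms as $t\to+\infty$ splits orthogonally along the multiplier ideals (Lemma \ref{l:rigid}), even though jumping numbers may accumulate \cite{KS}. The scheme of a monotonicity formula, a rigid limit and an iteration is familiar from the study of tangent cones, for instance in \cite{DS}. It gives no rate of convergence.
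\end{Remark}

\section{Preparations}

\subsection{$L^2$ method}

We use the optimal $L^2$ extension theorem in the following form.

\begin{Lemma}[see \cite{Bl,GZext,BL}]\label{l:OT}
Let $B\subset\C^k$ be a ball with centre $y_0$, let $\Omega\subset\C^d\times B$ be a bounded pseudoconvex open set, and let $w$ be plurisubharmonic on $\Omega$. Every holomorphic function $g$ on the slice $\Omega_{y_0}$ has a holomorphic extension $h$ to $\Omega$ with
$$\int_\Omega|h|^2e^{-w}\le\lambda(B)\int_{\Omega_{y_0}}|g|^2e^{-w},$$
provided that the right hand side is finite.
\end{Lemma}

The next lemma is a case of Berndtsson's positivity theorem (see \cite{B06,BL}). To cover singular weights, we recall how it follows from Lemma \ref{l:OT} by the method of \cite{GZext}.

\begin{Lemma}\label{l:convex}
Let $B\subset\C^n$ be a ball. Let $w_t$, $t\in\R$, be functions on $B$ such that $w_{\operatorname{Re}\tau}(z)$ is plurisubharmonic in $(z,\tau)\in B\times\C$, and $w_t\le w_{t'}+C|t-t'|$ for all $t,t'$. Let $H$ be the space of holomorphic functions for which the equivalent norms $\|h\|_t^2=\int_B|h|^2e^{-w_t}$ are finite. Then $\log\|\xi\|_t$ is convex in $t$ for every nonzero $\xi\in H^*$.
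\end{Lemma}

\begin{proof}
Fix $t$ and a disc $\Delta$ centred at $t$. Choose $g$ with $\|g\|_t=1$ and $|\xi(g)|=\|\xi\|_t$. By Lemma \ref{l:OT}, $g$ extends to $h$ on $B\times\Delta$ such that the mean of $\|h(\cdot,\tau)\|^2_{\operatorname{Re}\tau}$ over $\Delta$ is at most $1$. The Taylor series of $h$ in $\tau$ converges in $H$, so $\xi(h(\cdot,\tau))$ is holomorphic. Hence $\log\|\xi\|_t^2$ is at most the mean over $\Delta$ of
$$\log\|\xi\|^2_{\operatorname{Re}\tau}+\log\|h(\cdot,\tau)\|^2_{\operatorname{Re}\tau}.$$
The second term has nonpositive mean by Jensen's inequality. Thus the continuous function $\log\|\xi\|_{\operatorname{Re}\tau}$ is subharmonic, which is the assertion.
\end{proof}

\begin{Lemma}\label{l:cut}
Let $M$ be Stein, let $D\Subset M$ be a Stein open set, and let $(\varphi,\Psi)$ be admissible with $\varphi$ and $\varphi_p$ plurisubharmonic. Let $0\le a<b\le p$, $\epsilon>0$, $t\in\R$ and $x:=\Psi+t$. Let $\theta:\R\to[0,1]$ be smooth, with $\theta=1$ on $(-\infty,0]$, $\theta=0$ near $[\epsilon,+\infty)$ and $|\theta'|\le2/\epsilon$. Assume one of the following:

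$(1)$ $g$ is a holomorphic $(n,0)$ form on $D$, and $A:=e^{p\epsilon}\int_D|g|^2e^{-\varphi-px_+}<+\infty$;

$(2)$ $\Psi$ is plurisubharmonic, $g$ is a holomorphic $(n,0)$ form on $D\cap\{x<\epsilon\}$, and $A:=\int_{D\cap\{x<\epsilon\}}|g|^2e^{-\varphi}<+\infty$.

\noindent Then there is a holomorphic $(n,0)$ form $\tilde g$ on $D$ such that
$$\int_D\frac{|\tilde g-\theta(x)g|^2e^{-\varphi}}{e^{ax}+e^{bx}}\le\frac{8A}{(b-a)^2\epsilon^2}.$$
\end{Lemma}

\begin{proof}
Choose smooth strictly plurisubharmonic functions $\varphi^j\downarrow\varphi$ and $\varphi_p^j\downarrow\varphi_p$ near $\overline D$ (see \cite{FN}). In case $(2)$, take $\varphi^j_p=\varphi^j+p\Psi^j$ with $\Psi^j\downarrow\Psi$ smooth and plurisubharmonic. Put $x_j=(\varphi_p^j-\varphi^j)/p+t$, $\kappa(s)=\log(e^{as}+e^{bs})$ and $W_j=\varphi^j+\kappa(x_j)$. Since $0\le\kappa'\le p$, the sequence $W_j$ is decreasing and
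$$\sqrt{-1}\partial\bar\partial W_j\ge\kappa''(x_j)\sqrt{-1}\partial x_j\wedge\bar\partial x_j.$$
For $s\ge0$ we have $\kappa''(s)e^{\kappa(s)}=(b-a)^2/(e^{-as}+e^{-bs})\ge(b-a)^2/2$. In both cases $\theta(x_j)g$ is smooth on $D$. H\"ormander's estimate (see \cite[Chapter VIII]{Dbook}) gives $u_j$ with $\bar\partial u_j=\bar\partial(\theta(x_j)g)$ and
$$\int_D|u_j|^2e^{-W_j}\le\int_D\frac{\theta'(x_j)^2}{\kappa''(x_j)}|g|^2e^{-W_j}\le\frac{8}{(b-a)^2\epsilon^2}\int_{D\cap\{0\le x_j<\epsilon\}}|g|^2e^{-\varphi^j}.$$
The last integral is at most $A$. In case $(2)$, this follows from $x_j\ge x$. In case $(1)$, on $\{x_j<\epsilon\}$ we have $\varphi^j+p\epsilon\ge\max\{\varphi^j,\varphi_p^j+pt\}\ge\varphi+px_+$.

The holomorphic forms $\theta(x_j)g-u_j$ are bounded in $L^2(D)$, so a subsequence converges locally uniformly to a form $\tilde g$. As $x_j\to x$ almost everywhere, Fatou's lemma gives the estimate.
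\end{proof}

\subsection{Properties of the ideals $\I(\varphi_a)$}\label{sec:local}

Multiplier ideal sheaves are coherent, and membership in an ideal of $\cO_z$ is preserved by uniform convergence near $z$ (see \cite{Dbook,GR}). We need three known consequences of strong openness.

\begin{Lemma}\label{l:SO}
Let $u$ and $v$ be plurisubharmonic near $z$.

$(1)$ Every element of $\I(u)_z$ lies in $\I(u+\epsilon v)_z$ for all small $\epsilon>0$.

$(2)$ If $v(z)>-\infty$, then $\I(u+v)_z=\I(u)_z$.

$(3)$ If $e^{-au}$ is integrable near $z$ for all $a<1$, then $\I(u)_z$ is a radical ideal.
\end{Lemma}

\begin{proof}
If $g\in\I(u)_z$, then $g\in\I((1+\delta)u)_z$ for some $\delta>0$ by \cite{GZsoc}, so $|g|^2e^{-u}\in L^{1+\delta}$ near $z$. By Skoda's theorem \cite{Sk}, $e^{-\epsilon v}$ is integrable near $z$ for small $\epsilon$, and for all $\epsilon$ if $v(z)>-\infty$. H\"older's inequality gives $(1)$ and $(2)$. If $g^m\in\I((1+\delta)u)_z$ with $m\ge2$, we apply it to
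$$|g|^2e^{-u}=\big(|g|^{2m}e^{-(1+\delta)u}\big)^{\frac1m}\big(e^{-(1-\frac{\delta}{m-1})u}\big)^{\frac{m-1}m}$$
and obtain $(3)$.
\end{proof}

From here to the end of Section \ref{sec:rigid}, $K\subset\C^n$ is a closed ball, and $(\varphi,\Psi)$ is an admissible pair near $K$ with $\varphi$ and $\varphi_p$ plurisubharmonic. For an open ball $B=B(z,r)$, write $B^\epsilon=B(z,r+\epsilon)$. For $B\subset K$ and $a\in[0,p)$, denote
\begin{align*}
H(B)&:=\Big\{g\in\cO(B):\int_B|g|^2e^{-\varphi}<+\infty\Big\},\\
H_a(B)&:=\{g\in H(B):g_z\in\I(\varphi_a)_z\text{ for all }z\in B\}.
\end{align*}
The spaces $H_a(B)$ are closed in $H(B)=H_0(B)$ and decrease with $a$.

\begin{Lemma}\label{l:div}
For every $a\in[0,p)$ there are $b\in(a,p)$ and $C,q>0$ such that $\I(\varphi_a)=\I(\varphi_b)$ on $K$, and
$$\int_B|g|^2e^{-\varphi_b}\le C\epsilon^{-q}\int_{B^\epsilon}|g|^2e^{-\varphi}$$
whenever $B^\epsilon\subset K$ and $g\in H_a(B^\epsilon)$.
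\end{Lemma}

\begin{proof}
Let $h=(h_1,\dots,h_m)$ generate $\I(\varphi_a)$ near $K$. We have $\varphi_b\ge\varphi_a+\frac{b-a}p\varphi_p-O(1)$. By Lemma \ref{l:SO} and compactness, $|h|^2e^{-\varphi_b}$ is integrable near $K$ for some $b\in(a,p)$. This gives the equality of ideals. As $\varphi$ is bounded above on $K$, the mean value inequality reduces the estimate to
\begin{equation}\label{eq:ptw}
|g|\le C\epsilon^{-q'}|h|\sup_{B^{\epsilon/2}}|g|\quad\text{on }B,
\end{equation}
with $C$ and $q'$ independent of $B$, $\epsilon$ and $g$.

By Hironaka's theorem \cite{Hi}, there is a proper modification $\pi$ of a neighborhood of $K$ such that the functions $h_j\circ\pi$ generate a principal monomial ideal $(\zeta^\nu)$ in suitable local coordinates. Cover $\pi^{-1}(K)$ by relatively compact parts of finitely many such charts, on each of which $\pi$ is Lipschitz and $|\zeta^\nu|\le C|h\circ\pi|$. There is $\delta>0$, independent of $B$ and $\epsilon$, such that for every $\zeta\in\pi^{-1}(B)$ the closed polydisc of radius $3\delta\epsilon$ about $\zeta$ lies in one chart and is mapped into $B^{\epsilon/2}$.

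Choose $r_j\in\{\delta\epsilon,3\delta\epsilon\}$ with $||\zeta_j|-r_j|\ge\delta\epsilon$. On the torus with centre $\zeta$ and radii $r_j$, all coordinates have modulus at least $\delta\epsilon$. The maximum principle for the holomorphic function $(g\circ\pi)/\zeta^\nu$ gives
$$|g(\pi(\zeta))|\le|\zeta^\nu|(\delta\epsilon)^{-|\nu|}\sup_{B^{\epsilon/2}}|g|,$$
and \eqref{eq:ptw} follows.
\end{proof}

\subsection{Properties of the weighted norms}

For $t\in\R$ and $g\in H(B)$, denote
$$\|g\|^2_{t,B}:=\int_B|g|^2e^{-\varphi-p(\Psi+t)_+},\qquad d_a(g;t,B):=\inf_{h\in H_a(B)}\|g-h\|_{t,B}.$$
The weight equals $\max\{\varphi,\varphi_p+pt\}$, so Lemma \ref{l:convex} applies to these norms. We have $\|g\|^2_{0,B}=\int_B|g|^2e^{-\varphi}$ and
\begin{equation}\label{eq:equiv}
e^{-ps}\|g\|^2_{t,B}\le\|g\|^2_{t+s,B}\le\|g\|^2_{t,B}\qquad(s\ge0).
\end{equation}

The following lemma is the version for these norms of the monotonicity in \cite{BL,G19,NW}.

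\begin{Lemma}\label{l:mono}
For $a\in[0,p)$ and $g\in H(B)$, the function $e^{at}d_a(g;t,B)^2$ is increasing in $t$.
\end{Lemma}

\begin{proof}
We omit $B$ from the notation for the norms. Let $b\in(a,p]$, $t\ge0$ and $h\in H(B)$. Let $\tilde h$ be given by Lemma \ref{l:cut} $(1)$ with $\epsilon=1$. Since $e^{ax}+e^{bx}\le2e^{bt+a\Psi}$, we have
$$\int_B|\tilde h-\theta(x)h|^2e^{-\varphi_a}\le C_be^{bt}\|h\|_t^2,$$
with $C_b$ independent of $t$ and $h$. The function $(1-\theta(x))h$ vanishes on $\{\Psi\le-t\}$, and $\int_B|\theta(x)h|^2e^{-\varphi}\le e^p\|h\|_t^2$. Hence $\tilde h-h\in H_a(B)$ and $\|\tilde h\|_0^2\le C'_be^{bt}\|h\|_t^2$.

Let $\xi\in H(B)^*$ be nonzero and vanish on $H_a(B)$. Then $\xi(h)=\xi(\tilde h)$, so $\|\xi\|_t^2\le C_b'e^{bt}\|\xi\|_0^2$ for $t\ge0$. As $b>a$ is arbitrary, all slopes of the convex function $\log\|\xi\|_t^2$ are at most $a$. The lemma follows, because $d_a(g;t,B)$ is the supremum of $|\xi(g)|/\|\xi\|_t$ over such $\xi$.
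\end{proof}

We next prove an estimate in the opposite direction on $H_a$. Its constant does not depend on the level $t$, and the two balls may be exponentially close to each other.

\begin{Proposition}\label{p:decay}
For every $a\in[0,p)$ there are $C,\beta,t_0>0$ such that
$$\|g\|^2_{t+s,B}\le Ce^{-as}\|g\|^2_{t,B^\epsilon}$$
whenever $t\ge t_0$, $s\ge0$, $\epsilon\ge e^{-\beta t}$, $B^\epsilon\subset K$ and $g\in H_a(B^\epsilon)$.
\end{Proposition}

\begin{proof}
Take $b$ and $q$ from Lemma \ref{l:div}, and put $\sigma=(b-a)/2$ and $\beta=\sigma/(4q)$. Denote
$$Q(g;t,B):=\int_B|g|^2e^{-\varphi_a-(p-a)(\Psi+t)_+}.$$
In this proof, the constants and the meaning of ``$t$ large'' do not depend on $B$, $\epsilon$ or $g$.

\medskip
\emph{Step 1. If $t$ is large, $\epsilon\ge e^{-2\beta t}$, $B^\epsilon\subset K$ and $g\in\cO(B^\epsilon)$, then}
\begin{equation}\label{eq:step1}
Q(g;t+1,B)\le e^{-\sigma}Q(g;t,B^\epsilon).
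\end{equation}

We may assume that the right hand side is finite and that $t\ge1$. Write $B=B(z_0,r)$. For $A>0$ and $\tau\in\R$, consider on $B^\epsilon$ the weights
$$w_\tau=\max\{\varphi_a,\varphi_p+(p-a)\tau\}+A\Big(|z-z_0|-r-\epsilon+\frac{\epsilon\tau}{t+1}\Big)_+$$
and the norms $[h]_\tau^2=\int_{B^\epsilon}|h|^2e^{-w_\tau}$. They satisfy the hypotheses of Lemma \ref{l:convex}. The first term of $w_\tau$ is the weight in $Q(\cdot;\tau,\cdot)$, and $w_0=\varphi_a$. In particular, every $h$ of finite norm lies in $H_a(B^\epsilon)$.

We have $w_t\ge\varphi_b+2\sigma t$ on $B^\epsilon$, and $w_t\ge\varphi_a+A\epsilon/4$ outside $B^{3\epsilon/4}$. Lemma \ref{l:div} gives
$$[h]_t^2\le\big(C\epsilon^{-q}e^{-2\sigma t}+e^{-A\epsilon/4}\big)[h]_0^2 .$$
Here $\epsilon^{-q}\le e^{\sigma t/2}$. For large $t$ we can therefore choose $A$ so that $[h]_t^2\le e^{-\sigma t}[h]_0^2$ for all $h$. Dually, $[\xi]_t^2\ge e^{\sigma t}[\xi]_0^2$ for all $\xi$. By convexity, $[\xi]_{t+1}^2\ge e^{\sigma}[\xi]_t^2$ for all $\xi$, hence $[g]^2_{t+1}\le e^{-\sigma}[g]_t^2$. The second term of $w_{t+1}$ vanishes on $B$, so \eqref{eq:step1} holds.

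\medskip
\emph{Step 2. Iteration.}

Fix an integer $l$ with $\sigma l\ge p+\sigma$. On $\{\Psi\le-t-l\}$, the integrands of $Q(g;t,B)$ and $Q(g;t+l,B)$ coincide. Elsewhere, the integrand of $Q(g;t,B)$ is at most $e^{a(t+l)}$ times that of $\|g\|^2_{t,B}$. Using \eqref{eq:step1} $l$ times, we get
\begin{equation}\label{eq:step2}
Q(g;t,B)\le e^{a(t+l)}\|g\|^2_{t,B}+e^{-p-\sigma}Q(g;t,B^{\epsilon'})
\end{equation}
if $t$ is large, $\epsilon'\ge le^{-2\beta t}$, $B^{\epsilon'}\subset K$ and $g\in\cO(B^{\epsilon'})$.

Now let $\epsilon\ge e^{-\beta t}$ and $g\in H_a(B^\epsilon)$. Put $m=\lceil t\rceil$ and $\epsilon'=\epsilon/(2m)$, so that $\epsilon'\ge le^{-2\beta t}$ for large $t$. Applying \eqref{eq:step2} to the balls $B^{j\epsilon'}$ for $0\le j<m$, we obtain
$$Q(g;t,B)\le2e^{a(t+l)}\|g\|^2_{t,B^\epsilon}+e^{-(p+\sigma)t}Q(g;t,B^{\epsilon/2}).$$
By Lemma \ref{l:div} and \eqref{eq:equiv},
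$$Q(g;t,B^{\epsilon/2})\le\int_{B^{\epsilon/2}}|g|^2e^{-\varphi_b}\le C\epsilon^{-q}e^{pt}\|g\|^2_{t,B^\epsilon}\le Ce^{(p+\sigma)t}\|g\|^2_{t,B^\epsilon}.$$
Thus $Q(g;t,B)\le Ce^{at}\|g\|^2_{t,B^\epsilon}$. Finally, the inequality $p(x+s)_+\ge a(x+s)+(p-a)x_+$ gives $\|g\|^2_{t+s,B}\le e^{-a(t+s)}Q(g;t,B)$, and the proposition follows.
\end{proof}

\subsection{Rigidity of the limit norms}\label{sec:rigid}

The following lemma concerns families of norms defined on the whole real line.

\begin{Lemma}\label{l:rigid}
Let $\cH$ be a complex vector space with equivalent Hilbert norms $|\cdot|_s$, $s\in\R$. Let $\cH_a$, $a\in[0,p)$, be a decreasing family of closed subspaces with $\cH_0=\cH$. Assume that:

$(a)$ $\log|\xi|_s$ is convex in $s$ for every nonzero $\xi\in\cH^*$;

$(b)$ $e^{as}\dist_s(h,\cH_a)^2$ is increasing in $s$ for every $h\in\cH$ and every $a$;

$(c)$ for every $a$ there is $C_a$ with $|h|^2_{s'}\le C_ae^{-a(s'-s)}|h|_s^2$ for $h\in\cH_a$ and $s\le s'$;

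$(d)$ for every $a$ there is $b\in(a,p)$ with $\cH_b=\cH_a$.

\noindent Then for every $a$, the orthogonal complement of $\cH_a$ does not depend on $s$, and $e^{as}|h|_s^2$ is decreasing in $s$ for every $h\in\cH_a$.
\end{Lemma}

\begin{proof}
Call $a$ \emph{good} if the orthogonal complement of $\cH_a$ does not depend on $s$.

We first prove the last assertion for good $a$. Let $\xi\ne0$ vanish on the complement of $\cH_a$. Then $|\xi|_s$ is the norm of $\xi|_{\cH_a}$, so $(c)$ gives $|\xi|_s^2\le C_ae^{as}|\xi|_0^2$ for $s\le0$. The convex function $\log|\xi|_s^2-as$ is bounded above near $-\infty$, hence it is increasing on $\R$. For $h\in\cH_a$, the norm $|h|_s$ is the supremum of $|\xi(h)|/|\xi|_s$ over such $\xi$. Thus $e^{as}|h|_s^2$ is decreasing.

Next, let $b\in(0,p)$ and assume that every $a<b$ is good. We show that $b$ is good. Let $P_s$ be the orthogonal projection onto the complement of $\cH_b$ for the norm $|\cdot|_s$. Fix $s<s'$, $h\in\cH$ and $a<b$. Write $h=h_0+h_1$, where $h_1\in\cH_a$ and $h_0$ is orthogonal to $\cH_a$ for all the norms. Then $P_sh_0=P_{s'}h_0=h_0$. The vector $v=P_sh_1$ lies in $\cH_a$, and
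$$P_{s'}v=P_{s'}h_1,\qquad\dist_s(v,\cH_b)=|v|_s\le|h|_s.$$
By the previous paragraph and $(b)$,
$$|P_sh-P_{s'}h|_{s'}^2=|v|^2_{s'}-\dist_{s'}(v,\cH_b)^2\le\big(e^{-a(s'-s)}-e^{-b(s'-s)}\big)|h|_s^2 .$$
Letting $a\uparrow b$, we get $P_s=P_{s'}$.

Clearly $0$ is good. If some number were not good, the infimum $b$ of such numbers would be good by what we have just proved. By $(d)$, all numbers slightly larger than $b$ would be good too, which is a contradiction.
\end{proof}

By Lemma \ref{l:div}, we can fix $\delta\in(0,p-1)$ such that $\I(\varphi_1)=\I(\varphi_{1+\delta})$ on $K$.

\begin{Proposition}\label{p:key}
Let $s_0>0$, $\eta>0$ and $\vartheta:=e^{-\delta s_0}$. There are $\beta,t_0>0$ such that
$$e^{s_0}\|g\|^2_{t+s_0,B}\le(1-\vartheta)\,d_1(g;t,B^\epsilon)^2+(\vartheta+\eta)\|g\|^2_{t,B^\epsilon}$$
whenever $t\ge t_0$, $\epsilon\ge e^{-\beta t}$, $B^\epsilon\subset K$ and $g\in\bigcap_{a<1}H_a(B^\epsilon)$.
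\end{Proposition}

\begin{proof}
Suppose not. Then for every $k\ge1$ there are $t_k\ge k$, $\epsilon_k\ge e^{-t_k/k}$, a ball $B_k$ with $B_k^{\epsilon_k}\subset K$, and $g_k\in\bigcap_{a<1}H_a(B_k^{\epsilon_k})$ such that $\|g_k\|_{t_k,B_k^{\epsilon_k}}=1$ and
\begin{equation}\label{eq:contra}
e^{s_0}\|g_k\|^2_{t_k+s_0,B_k}>(1-\vartheta)\,d_1(g_k;t_k,B_k^{\epsilon_k})^2+\vartheta+\eta .
\end{equation}

\emph{Step 1. The limit space.}

Let $\lim_\omega$ denote the limit in $k$ along a fixed free ultrafilter. For $m\ge0$, put $B_{k,m}=B_k^{2^{-m}\epsilon_k}$. Let $E_m$ be the space of sequences $h=(h_k)$ with $h_k\in H(B_{k,m})$ and $\sup_k\|h_k\|_{t_k,B_{k,m}}<+\infty$. It carries the seminorms
$$|h|_{s,m}:=\lim_\omega\|h_k\|_{t_k+s,B_{k,m}}\qquad(s\in\R).$$
Restriction gives $E_m\subset E_{m+1}$ and $|h|_{s,m+1}\le|h|_{s,m}$. On $E=\bigcup_mE_m$, put $|h|_s=\lim_{m}|h|_{s,m}$. These seminorms satisfy the parallelogram law, and they are equivalent by \eqref{eq:equiv}. Let $\cH$ be the completion of $E$ modulo null vectors. Let $\cH_a$ be the closure of the image of
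$$E^a:=\bigcup_m\{h\in E_m:h_k\in H_a(B_{k,m})\text{ for all }k\}.$$
For $h\in E$ we have
\begin{equation}\label{eq:dist}
\dist_s(h,\cH_a)=\lim_m\lim_\omega d_a(h_k;t_k+s,B_{k,m}),
\end{equation}
where the limit in $m$ is decreasing. Indeed, for each large $m$ the orthogonal projections of the $h_k$ onto $H_a(B_{k,m})$ form an element of $E^a$, which gives ``$\le$''. Conversely, if $h'\in E^a$ and $m$ is large, then $\|h_k-h_k'\|_{t_k+s,B_{k,m}}\ge d_a(h_k;t_k+s,B_{k,m})$ for all $k$, which gives ``$\ge$''.

\medskip
\emph{Step 2. The hypotheses of Lemma \ref{l:rigid} hold.}

Condition $(b)$ follows from \eqref{eq:dist} and Lemma \ref{l:mono}, and $(d)$ follows from Lemma \ref{l:div}.

For fixed $m$, $s$ and $\beta>0$, we have $2^{-m-1}\epsilon_k\ge e^{-\beta(t_k+s)}$ for large $k$. Hence Proposition \ref{p:decay} gives $|h|^2_{s',m+1}\le C_ae^{-a(s'-s)}|h|^2_{s,m}$ for $h\in E^a$, $s\le s'$ and large $m$. This proves $(c)$.

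Let $\xi\in\cH^*$. Modulo null vectors, $(E_m,|\cdot|_{0,m})$ is an ultraproduct of Hilbert spaces, hence a Hilbert space (see \cite{He}). By the Riesz theorem, there are functionals $\xi_k$ on $H(B_{k,m})$, with $\|\xi_k\|_{t_k,B_{k,m}}$ bounded, such that $\xi(h)=\lim_\omega\xi_k(h_k)$ on $E_m$. The norm of $\xi$ with respect to $|\cdot|_{s,m}$ is $\lim_\omega\|\xi_k\|_{t_k+s,B_{k,m}}$, and $|\xi|_s$ is the supremum of these numbers over $m$. Log-convexity is preserved by limits and suprema, so $(a)$ follows from Lemma \ref{l:convex}.

\medskip
\emph{Step 3. The contradiction.}

The vector $g=(g_k)$ lies in $\cH_a$ for all $a<1$, and $|g|_0\le1$. By Lemma \ref{l:rigid}, we can write $g=g'+g''$, where $g''\in\cH_1=\cH_{1+\delta}$ and $g'$ is orthogonal to $\cH_1$ for all the norms. Then $g'\in\cH_a$ for all $a<1$. The same lemma gives $e^{s_0}|g'|^2_{s_0}\le|g'|_0^2$ and $e^{s_0}|g''|^2_{s_0}\le\vartheta|g''|_0^2$. Therefore
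\begin{align*}
\lim_\omega e^{s_0}\|g_k\|^2_{t_k+s_0,B_k}\le e^{s_0}|g|^2_{s_0}&\le(1-\vartheta)|g'|_0^2+\vartheta|g|_0^2\\
&\le(1-\vartheta)\lim_\omega d_1(g_k;t_k,B_k^{\epsilon_k})^2+\vartheta,
\end{align*}
where the last inequality uses \eqref{eq:dist}. This contradicts \eqref{eq:contra}.
\end{proof}

\subsection{Some required results}

The following two results are used only for the applications.

\begin{Lemma}[see {\cite{G19} and \cite[Theorem 1.4]{GMY3}}]\label{l:guan}
Let $M$ be Stein, and let $\varphi$ and $\psi<0$ be plurisubharmonic on $M$. Let $Z_0\subset\{\psi=-\infty\}$, let $J_z\supset\I(\varphi+\psi)_z$ be an ideal for each $z\in Z_0$, and let $f$ be a holomorphic $(n,0)$ form near $Z_0$. Let $G(t)$ be the infimum of $\int_{\{\psi<-t\}}|F|^2e^{-\varphi}$ over the holomorphic forms $F$ on $\{\psi<-t\}$ with $(F-f)_z\in\cO(K_M)_z\otimes J_z$ for all $z\in Z_0$. Then $e^tG(t)$ is increasing on $[0,+\infty)$.
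\end{Lemma}

Indeed, unless $G\equiv+\infty$, the function $G(-\log r)$ is concave and tends to $0$ as $r\to0$.

\begin{Lemma}[see {\cite[Theorem 1.1]{B06}}]\label{l:berg}
If $\Omega\subset\C^d\times\C^k$ is a pseudoconvex open set with bounded slices $\Omega_y$, then $\log\cK_{\Omega_y}(x)$ is plurisubharmonic in $(x,y)\in\Omega$.
\end{Lemma}

\section{Proofs of Theorem \ref{thm:main}, Corollary \ref{cor:measure} and Corollary \ref{cor:JM}}

In the setting of Theorem \ref{thm:main}, denote $\chi_\alpha:=(\chi-\alpha)_+$ for $\alpha\ge0$, and
$$N(\chi,F;t):=e^t\int_M\chi|F|^2e^{-\varphi-p(\Psi+t)_+}.$$
Since $p(\Psi+t)_+\ge a(\Psi+t)$ for $a\in[0,1)$, condition \eqref{eq:hyp} gives
\begin{equation}\label{eq:subexp}
e^t\int_{\supp\chi}|f|^2e^{-\varphi-p(\Psi+t)_+}\le e^{o(t)}\qquad(t\to+\infty).
\end{equation}
The next proposition contains the approximate monotonicity, the slow variation and the asymptotic minimality of $f$ in one inequality.

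\begin{Proposition}\label{p:master}
For all $s>0$ and $\eta>0$ there are $\gamma,t_0>0$ such that
\begin{equation}\label{eq:master}
N(\chi_\alpha,f;t+s)\le(1+\eta)N(\chi_\alpha,F;t')+e^{-\gamma t}
\end{equation}
for all $\alpha\ge0$, all $t'\ge t\ge t_0$, and every holomorphic $(n,0)$ form $F$ on $\{\chi>0\}$ such that $F-f$ is a section of $\cO(K_M)\otimes\I(\varphi_1)$.
\end{Proposition}

\begin{proof}
Use a finite smooth partition of unity on $\supp\chi$, subordinate to small coordinate balls. Near each closed ball $K$, we add one smooth function $\rho$ to $\varphi$ and $\varphi_p$ to make them plurisubharmonic, and we multiply the cut-off function by $e^\rho$. The resulting cut-off functions have Lipschitz constants bounded independently of $\alpha$. It therefore suffices to work in the setting of Section \ref{sec:local}, and to prove \eqref{eq:master} uniformly, with $\chi_\alpha$ replaced by any $1$-Lipschitz function $\tilde\chi\ge0$ such that $\{\tilde\chi>0\}\subset K\cap\{\chi>0\}$. Put $S=K\cap\supp\chi$.

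\medskip
\emph{Step 1. An estimate on balls.}

For a ball $B\subset S$, put $P(t,B)=e^t\|f\|^2_{t,B}$ and $R(t,B)=e^td_1(f;t,B)^2$. The function $R$ increases with $B$, and it increases with $t$ by Lemma \ref{l:mono}. Let $\vartheta=e^{-\delta s}$, and choose $\eta_1\in(0,1-\vartheta)$ with $\frac{1-\vartheta}{1-\vartheta-\eta_1}\le1+\frac\eta2$. Proposition \ref{p:key} gives $\beta>0$ such that
$$P(t+s,B)\le(1-\vartheta)R(t,B^\epsilon)+(\vartheta+\eta_1)P(t,B^\epsilon)$$
if $t$ is large, $\epsilon\ge e^{-\beta t}$ and $B^\epsilon\subset S$.

Let $\epsilon\ge e^{-\beta t/4}$ and $l=\lfloor t/(2s)\rfloor$. For large $t$ we have $\epsilon/l\ge e^{-\beta t/2}$. So for $0\le j<l$ we can apply this inequality at the level $t-js$ to the balls $B^{j\epsilon/l}\subset B^{(j+1)\epsilon/l}$. This gives
$$P(t+s,B)\le\Big(1+\frac\eta2\Big)R(t,B^\epsilon)+(\vartheta+\eta_1)^lP(t+s-ls,B^\epsilon).$$
By \eqref{eq:subexp}, the last term decays exponentially, uniformly in $B$. Hence there is $\gamma_1\in(0,\beta/4]$ such that, for large $t$, $\epsilon=e^{-\gamma_1t}$, $B^\epsilon\subset S$ and $t'\ge t$,
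\begin{equation}\label{eq:balls}
P(t+s,B)\le\Big(1+\frac\eta2\Big)R(t',B^\epsilon)+e^{-\gamma_1t}.
\end{equation}

\emph{Step 2. Averaging over the centres.}

Put $r=e^{-\gamma_1t/(4n)}$, $r'=r+e^{-\gamma_1t}$ and $\chi^-(z)=\inf_{B(z,r')}\tilde\chi$. Then
$$\tilde\chi(\zeta)-2r'\le\chi^-(z)\le\tilde\chi(\zeta)\quad\text{if }|z-\zeta|<r'.$$
If $\chi^-(z)>0$, the closure of $B(z,r')$ lies in $\{\tilde\chi>0\}$. In that case $F-f\in H_1(B(z,r'))$, so $R(t',B(z,r'))\le e^{t'}\|F\|^2_{t',B(z,r')}$.

Take $B=B(z,r)$ in \eqref{eq:balls}, multiply by $\chi^-(z)/\lambda(B)$ and integrate in $z$. By Fubini's theorem and \eqref{eq:subexp},
$$N(\tilde\chi,f;t+s)-2r'e^{o(t)}\le\Big(1+\frac\eta2\Big)\Big(\frac{r'}r\Big)^{2n}N(\tilde\chi,F;t')+Cr^{-2n}e^{-\gamma_1t}.$$
Here $r'/r\to1$, and both error terms decay exponentially, uniformly in $\tilde\chi$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
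Write $N_\alpha(t)=N(\chi_\alpha,f;t)$ and $N=N_0$. By \eqref{eq:subexp}, $N(t+1)\le N_\alpha(t+1)+\alpha e^{o(t)}$. Apply \eqref{eq:master} with $F=f$, $s=1$ and $\alpha=e^{-t}$. Letting $t'\to+\infty$, then $t\to+\infty$ and then $\eta\to0$, we get
\begin{equation}\label{eq:inner}
\limsup_{t\to+\infty}N(t)\le\sup_{\alpha>0}\liminf_{t\to+\infty}N_\alpha(t)\le\liminf_{t\to+\infty}N(t).
\end{equation}

Assume that $\chi$ vanishes on $Z$. For $\alpha>0$, the support of $\chi_\alpha$ does not meet $Z$. The function $e^{t-p(\Psi+t)_+}$ is at most $e^{-\Psi}$ and tends to $0$ almost everywhere. By dominated convergence, $N_\alpha(t)\to0$. Since $e^tV_\chi(t)\le N(t)$, statement $(1)$ follows from \eqref{eq:inner}.

Assume now that $\chi(z_0)>0$ for some $z_0\in Z$. On a small coordinate ball $B$ about $z_0$, make the weights plurisubharmonic as above. The form $f$ does not lie in the closed subspace $H_1(B)$. By Lemma \ref{l:mono}, for $t\ge0$,
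$$N(t)\ge C^{-1}e^td_1(f;t,B)^2\ge C^{-1}d_1(f;0,B)^2>0 .$$
So the error term in \eqref{eq:master} is negligible. Taking $F=f$ and $\alpha=0$, we obtain
$$N(t+s)\le(1+o(1))N(t),\qquad N(t)\le(1+o(1))\inf_{t'\ge t}N(t')$$
for every $s>0$. Thus $N(t+s)/N(t)\to1$, and $N$ is asymptotic to the increasing function $\inf_{t'\ge t}N(t')$.

It remains to compare $N$ with $V_\chi$. By Fubini's theorem,
$$e^{(p-1)t}N(t)=\int_{-\infty}^tpe^{p\tau}V_\chi(\tau)\,d\tau .$$
As $V_\chi$ is decreasing, it follows that
$$e^tV_\chi(t+s)\le\frac{e^{(p-1)s}N(t+s)-N(t)}{e^{ps}-1}\le e^tV_\chi(t).$$
Divide by $N(t)$, let $t\to+\infty$, and then let $s\to0$. We get $e^tV_\chi(t)/N(t)\to\frac{p-1}p$. Statement $(2)$ holds with $L(t)=\frac{p-1}p\inf_{t'\ge t}N(t')$.
\end{proof}

In both cases $\Lambda(\chi)=\frac{p-1}{p}\lim_{t\to+\infty}N(t)$. Hence \eqref{eq:inner} also gives
\begin{equation}\label{eq:sup}
\Lambda(\chi)=\sup_{\alpha>0}\Lambda(\chi_\alpha).
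\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:measure}]
By Fubini's theorem, the integral over $\{-t-1<\Psi<-t\}$ equals
$$e^tV_\chi(t)-\lim_{\tau\uparrow t+1}e^\tau V_\chi(\tau)+\int_t^{t+1}e^\tau V_\chi(\tau)\,d\tau .$$
This is $o(1)$ in case $(1)$ of Theorem \ref{thm:main}, and $(1+o(1))L(t)$ in case $(2)$. So it tends to $\Lambda(\chi)$.

The functional $\Lambda$ is additive, positively homogeneous and monotone. Let $M_0$ be the union of the open sets $\{\chi>0\}$ over all $\chi$ with $\Lambda(\chi)<+\infty$. It contains $M\setminus Z$, and $\Lambda(\chi)$ is finite whenever $\supp\chi\subset M_0$. By the Riesz theorem, $\Lambda$ is represented on these functions by a Radon measure $\mu$ on $M_0$, which vanishes outside $Z$. Put $\mu(E)=+\infty$ for every Borel set $E\not\subset M_0$.

If $\{\chi>0\}\not\subset M_0$, then $\Lambda(\chi)$ and $\int\chi\,d\mu$ are both infinite. Otherwise $\supp\chi_\alpha\subset M_0$ for all $\alpha>0$, and $\Lambda(\chi)=\int\chi\,d\mu$ by \eqref{eq:sup} and monotone convergence.
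\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:JM}]
$(1)$ We use the weights of \cite{GZeff,BGY,GMY3}:
$$\Psi=\min\{2c\psi-\log|I|^2,0\},\qquad\varphi=2\max\{2c\psi,\log|I|^2\}.$$
The pair is admissible, because $\varphi+2\Psi=4c\psi$. The function $\sum_{i,j}|f_if_j|^2e^{-\varphi}=|I|^4e^{-\varphi}$ is at most $1$, and it equals $1$ on $\{\Psi<0\}$. For $a\in[0,1)$ and $\epsilon\in(0,1)$,
$$|I|^4e^{-\varphi-a\Psi}\le1+\big(|I|^2e^{-2c(1-\epsilon)\psi}\big)^a\big(e^{-\frac{2ca\epsilon}{1-a}\psi}\big)^{1-a}.$$
For small $\epsilon$, the right hand side is integrable on $\supp\chi$, by Skoda's theorem and H\"older's inequality. Moreover $|I|^4e^{-\varphi-\Psi}\ge|I|^2e^{-2c\psi}-1$. By strong openness, this is not integrable near any point $z$ with $c_z^I(\psi)=c$.

Take a partition of unity subordinate to coordinate charts, and absorb the density of $dV_M$ into the cut-off functions. With $t=-2\log r$, the integral in $(1)$ becomes a finite sum of functions as in Theorem \ref{thm:main}, for the forms $f_if_j$. At least one of them is in case $(2)$. We take $L$ to be the sum of the functions given by that case.

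$(2)$ Write $v_\rho(r)$ for the volume in the statement. Suppose first that every ball $B(o,\rho)$ contains a point $z$ with $c':=c_z^I(\psi)<c$. We have $c'>0$ by Skoda's theorem, and
$$c\psi-\log|I|\le\frac c{c'}(c'\psi-\log|I|)+O(1)$$
near $z$. Inequality \eqref{eq:JM} at $z$ gives $v_\rho(r)\ge C^{-1}r^{2c'/c}$ for small $r$. So the limit is $+\infty$.

Otherwise $c_z^I(\psi)\ge c$ near $o$, and \eqref{eq:hyp2} holds near $o$ for all the forms $f_if_j$. Let $\mu$ be the sum of their Ohsawa measures. By $(1)$, it is positive on every ball $B(o,\rho)$. Approximating the indicator function of the ball from below, we get $\liminf_{r\to0} r^{-2}v_\rho(r)\ge\mu(B(o,\rho))$. This settles the case where $\mu$ is infinite on all these balls. If $\mu$ is finite near $o$, approximation from above shows that the limit is $\mu(B(o,\rho))$ whenever $\rho$ is small and $\mu(\partial B(o,\rho))=0$. Only countably many small $\rho$ are excluded.
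\end{proof}

\section{Proofs of Theorem \ref{thm:G} and Corollary \ref{cor:isolated}}

\begin{proof}[Proof of Theorem \ref{thm:G}]
The pair $(\varphi,\psi)$ is admissible for every $p>1$. Fix $p>1$, $\epsilon>0$, $\eta>0$, and a Stein open set $D\Subset M$ containing $\supp\chi$. Let $t>\epsilon$ and $x=\psi+t$. Let $F$ be a form as in the definition of $G(t-\epsilon)$, with $A:=\int_{\{x<\epsilon\}}|F|^2e^{-\varphi}<+\infty$. Let $\tilde F$ be given by Lemma \ref{l:cut} $(2)$ with $a=1$ and $b=p$. As $e^x+e^{px}\le2e^{px_+}$, the triangle inequality gives
$$\int_D|\tilde F|^2e^{-\varphi-px_+}\le\Big(1+\frac4{(p-1)\epsilon}\Big)^2A .$$

On $D\cap\{x<0\}$, the function $|\tilde F-F|^2e^{-\varphi-\psi}$ is integrable. Hence $\tilde F-f$ belongs to $\cO(K_M)\otimes\I(\varphi+\psi)$ at every point of $D$ where $\psi=-\infty$. At the other points of $D$ the same holds by Lemma \ref{l:SO} $(2)$, since $\tilde F$ and $f$ belong to $\cO(K_M)\otimes\I(\varphi)$.

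Apply Proposition \ref{p:master} at the level $t-1$, with $s=1$ and $t'=t$, and take the infimum over $F$. For large $t$ we get
$$e^tV_\chi(t)\le N(\chi,f;t)\le(1+\eta)\Big(1+\frac4{(p-1)\epsilon}\Big)^2e^tG(t-\epsilon)+o(1).$$
By Lemma \ref{l:guan}, $G(t-\epsilon)\le e^\epsilon G(t)$. Choosing $\epsilon$ and $\eta$ small and then $p$ large, we obtain \eqref{eq:asmin}.

The limit of $e^tG(t)$ exists by Lemma \ref{l:guan}. By \eqref{eq:asmin}, it is at least $\sup_{\chi\le1}\Lambda(\chi)=\mu(M)$.

For the converse, let $D_j\Subset M$ be an increasing sequence of Stein domains which exhausts $M$, and let $G_j$ be the minimal $L^2$ integral on $D_j$. Choose $\chi\in\Lip(M)$ with $\chi\le1$ and $\chi=1$ on $D_j$. For $t'\ge t$, Lemma \ref{l:guan} gives
$$e^tG_j(t)\le e^{t'}G_j(t')\le e^{t'}V_\chi(t').$$
Hence $e^tG_j(t)\le\mu(M)$. If $\mu(M)$ is finite, a sequence of almost minimizers for $G_j(t)$ has a subsequence which converges locally uniformly on $\{\psi<-t\}$. The limit satisfies the conditions in the definition of $G(t)$, and Fatou's lemma gives $e^tG(t)\le\mu(M)$.
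\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:isolated}]
By Lemma \ref{l:SO}, $\psi(o)=-\infty$ and $\I(\psi)$ is the ideal sheaf of $o$. With $\varphi=0$ and $f=1$, we therefore have $G(t)=1/\cK_{D_t}(o)\le\lambda(D_t)$ and $e^tG(t)\ge G(0)>0$. Choose $\chi\in\Lip(D)$ with $\chi\le1$ and $\chi=1$ near $o$. Then
$$e^t\big(\lambda(D_t)-V_\chi(t)\big)\le\int_{D_t}(1-\chi)e^{-\psi}\to0 .$$
Now \eqref{eq:asmin} gives $\lambda(D_t)/G(t)\to1$.

The function $\ell(t)=t+\log G(t)$ is increasing. It is concave by Lemma \ref{l:berg}, applied to $\{(z,\tau):\psi(z)+\operatorname{Re}\tau<0\}$. It is $o(t)$, because $\lambda(D_t)=O(e^{-at})$ for all $a<1$.

Conversely, let $\ell$ be increasing and concave with $\ell(t)=o(t)$. Near $-\infty$, the function $x+\ell(-x)$ is concave, is strictly increasing and tends to $-\infty$. Its inverse is convex and increasing. So the equation $\psi+\ell(-\psi)=\log(\pi^n|z|^{2n}/n!)$ defines a negative plurisubharmonic function $\psi$ on a small ball about $0$. It satisfies $\lambda(D_t)=e^{-t+\ell(t)}$ for large $t$, and hence it satisfies the hypotheses.
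\end{proof}

\section{Proof of Theorem \ref{thm:adj}}

By Lemma \ref{l:SO}, $\I(\psi)$ is the ideal sheaf of $Z$, and $Z\subset\{\psi=-\infty\}$. Let $U\subset\Omega$ be a pseudoconvex domain and $h\in\cO(U)$. Let $G_U(t;h)$ be the infimum of $\int|F|^2$ over the holomorphic functions $F$ on $U\cap\{\psi<-t\}$ which equal $h$ on $Z\cap U$. Theorem \ref{thm:G} for the form $h$, together with Corollary \ref{cor:measure} for the cut-off functions $\chi|h|^2$, gives
\begin{equation}\label{eq:Gh}
e^tG_U(t;h)\uparrow\int_U|h|^2d\mu\qquad(t\to+\infty).
\end{equation}

\emph{Step 1. Statement $(1)$.}

We may assume that $\mu(U\setminus S)<+\infty$. Every point of $S$ is the centre of a ball $B\subset U$ with a holomorphic function $g$ which vanishes on $S\cap B$ and whose zero set is nowhere dense in $Z\cap B$. The domain $B'=B\setminus\{g=0\}$ is pseudoconvex. Square integrable holomorphic functions extend across $\{g=0\}$, and $Z\cap B'$ is dense in $Z\cap B$. Hence $G_{B'}(t;1)=G_B(t;1)$. By \eqref{eq:Gh}, $\mu(B)=\mu(B')<+\infty$, so $\mu(S\cap B)=0$. Countably many such balls cover $S$, and $(1)$ follows.

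\medskip
\emph{Step 2. The lower bound in $(2)$.}

Write $\psi_y=\psi(\cdot,y)$. For every $y$, the function $e^{-\psi_y}$ is not integrable near $0$. Otherwise Lemma \ref{l:OT} would give an element of $\I(\psi)_{(0,y)}$ which does not vanish at $(0,y)$. Apply Lemma \ref{l:guan} on $\Delta^d$, with $Z_0=\{0\}$ and the maximal ideal. It shows that $\log\cK_t(y)-t$ decreases with $t$; this is obvious when $\psi_y\equiv-\infty$. These functions are plurisubharmonic in $y$ by Lemma \ref{l:berg}. So their limit $\psi_Z$ is plurisubharmonic or identically $-\infty$.

By Fubini's theorem, for almost every $y$ the function $\psi_y$ is log canonical, with non-integrability locus $\{0\}$. For such $y$, Theorem \ref{thm:G} on $\Delta^d$ and Corollary \ref{cor:measure} give
$$\lim_{t\to+\infty}e^t\int_{\{\psi_y<-t\}}\chi(x,y)\,d\lambda(x)=\chi(0,y)e^{-\psi_Z(y)}.$$
This proves $(2)$ when $k=0$. Let $k\ge1$. Regard $\mu$ as a measure on $\Delta^k$, and put $\mu'=e^{-\psi_Z}\lambda$. By Fatou's lemma,
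\begin{equation}\label{eq:lower}
\int\chi(0,y)\,d\mu'\le\int\chi(0,y)\,d\mu\qquad(\chi\in\Lip(\Omega)).
\end{equation}
If $\psi_Z\equiv-\infty$, this is already an equality. From now on we assume that $\psi_Z\not\equiv-\infty$.

\medskip
\emph{Step 3. For every ball $B\Subset\Delta^k$ with centre $y_0$ and $\psi_Z(y_0)>-\infty$, there is $h\in\cO(B)$ with}
\begin{equation}\label{eq:mep}
h(y_0)=1,\qquad\int_B|h|^2d\mu\le A:=\lambda(B)e^{-\psi_Z(y_0)}.
\end{equation}

This is an analogue of the minimal extension property of \cite{HPS}. Put $U=\Delta^d\times B$. On $\{\psi_{y_0}<-t\}$ there is a holomorphic function with value $1$ at $0$ and square norm $1/\cK_t(y_0)\le e^{-t-\psi_Z(y_0)}$. Extend it to $U\cap\{\psi<-t\}$ by Lemma \ref{l:OT}, and let $h_t\in\cO(B)$ be the restriction of the extension to $Z$. Then $h_t(y_0)=1$, and by Lemma \ref{l:guan},
$$e^\tau G_U(\tau;h_t)\le e^tG_U(t;h_t)\le A\qquad(0\le\tau\le t).$$
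Taking $\tau=0$, we see that the $h_t$ are locally bounded. Let $h$ be their limit along a sequence $t\to+\infty$. By Montel's theorem and Fatou's lemma, $e^\tau G_U(\tau;h)\le A$ for all $\tau\ge0$. Now \eqref{eq:mep} follows from \eqref{eq:Gh}.

\medskip
\emph{Step 4. If the Lelong number of $\psi_Z$ at $y_1$ is zero, then}
\begin{equation}\label{eq:density}
\limsup_{r\to0}\frac{\mu(\overline B(y_1,r))}{\mu'(\overline B(y_1,r))}\le1 .
\end{equation}

Let $m(r)$ be the maximum of $\psi_Z$ on $\overline B(y_1,r)$. It is convex in $\log r$, and its slope tends to $0$ as $r\to0$. Fix $\alpha\in(0,1)$. Then $m(4r)-m(\alpha r)\to0$.

Choose $y_0\in\overline B(y_1,\alpha r)$ with $\psi_Z(y_0)=m(\alpha r)$. Let $h$ be given by Step 3 for the ball $B=B(y_0,(1+2\alpha)r)\subset B(y_1,4r)$. By the mean value property, \eqref{eq:lower} and \eqref{eq:mep},
$$\frac1{\lambda(B)}\int_B|h-1|^2d\lambda=\frac1{\lambda(B)}\int_B|h|^2d\lambda-1\le e^{m(4r)-m(\alpha r)}-1\to0 .$$
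The ball $\overline B(y_1,r)$ has distance at least $\alpha r$ from $\partial B$, so $|h-1|=o(1)$ uniformly on it. Using \eqref{eq:mep} again, we get
$$\mu(\overline B(y_1,r))\le(1+o(1))\lambda(B)e^{-m(\alpha r)}\le(1+o(1))(1+2\alpha)^{2k}\mu'(\overline B(y_1,r)).$$
As $\alpha$ is arbitrary, \eqref{eq:density} holds.

\medskip
\emph{Step 5. The upper bound in $(2)$.}

The balls $B$ of Step 3 cover $\Delta^k$. Fix one of them, with its function $h$, and put $B'=B\setminus\{h=0\}$. By \eqref{eq:lower} and \eqref{eq:mep}, $\mu'$ and $\mu$ are Radon measures on $B'$, and $\mu'\le\mu$ there.

By Siu's theorem \cite{Siu}, the points where $\psi_Z$ has a positive Lelong number form a countable union of proper analytic subsets. By statement $(1)$, the part of this set in $B'$ has $\mu$-measure zero. At all other points of $B'$ we have \eqref{eq:density}. The differentiation theorem for Radon measures \cite[Lemma 2.13]{Ma} gives $\mu\le\mu'$ on $B'$. Hence $\mu=\mu'$ on $B'$.

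Using $(1)$ once more, we obtain $\mu(W)=\mu(W\cap B')=\mu'(W)$ for every open set $W\subset B$. Therefore $\mu$ and $\mu'$ give the same integral to every nonnegative continuous function supported in $B$. By a partition of unity, \eqref{eq:lower} is an equality for every $\chi\in\Lip(\Omega)$. This completes the proof of Theorem \ref{thm:adj}. \qed

\end{document}
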